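\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Time regularity -- Parametrix and unique continuation]{On the time regularity of wave and Schr\"odinger operators. Parametrix and unique continuation}
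\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much regularity in time is needed in the unique continuation theorem of Tataru, Robbiano--Zuily and H\"ormander for wave and Schr\"odinger equations. The answer is an explicit necessary and sufficient condition on the Denjoy--Carleman class of the coefficients. The proof uses the parametrix of an ultrapolynomial as a weight in a Carleman estimate. In particular, for waves analyticity can be relaxed to every quasianalytic class under consideration, and even to classes that contain cut-off functions. For Schr\"odinger operators, $2$ is the optimal Gevrey index.
\end{abstract}

\maketitle

\section*{Introduction}

Unique continuation across non-characteristic hypersurfaces underlies much of the control theory and the inverse theory of wave equations. It holds for analytic coefficients by Holmgren's theorem. For smooth coefficients one needs a pseudoconvexity condition \cite[Chapter 28]{HorBook}, which many timelike hypersurfaces violate. After work of Robbiano \cite{Rob}, Tataru \cite{Tat95} discovered that analyticity in the time variable alone restores uniqueness. The theorem was extended by Robbiano and Zuily \cite{RZ}, H\"ormander \cite{Hor97} and Tataru \cite{Tat99}, and was made quantitative in \cite{BKL,LL}. Some hypothesis on the time dependence is necessary: there are counterexamples with smooth coefficients \cite{AB,Kum,LZ,Tak}, and H\"ormander \cite{Hor00} gave counterexamples of Gevrey class. For Schr\"odinger operators with a time-independent Lipschitz metric, Filippas, Laurent and L\'eautaud \cite{FLL} relaxed analyticity of the lower order terms to Gevrey regularity of order $2$. These results leave open the problem of finding the regularity in time that is really needed. To our knowledge, no class beyond the analytic one was known to suffice for waves, and it was not known whether the Gevrey index $2$ is optimal for Schr\"odinger operators.

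In this article we solve this problem in the scale of Denjoy--Carleman classes $\{M_p\}$ with $M_p/p!$ log-convex. Write $m_p=M_p/M_{p-1}$ and let the space dimension be at least two. We prove in Theorem \ref{main} that unique continuation holds across all non-characteristic hypersurfaces, for all wave operators (resp. Schr\"odinger operators) with coefficients of class $\{M_p\}$ in time, if and only if
\[
\sum_{p=1}^\infty\frac1{p^{1/3}m_p^{2/3}}=\infty\qquad\left(\mbox{resp. }\sum_{p=1}^\infty\frac1{p^{1/3}m_p^{1/3}}=\infty\right).
\]
The metric may depend on time. In the space variables it need only be Lipschitz, and the lower order terms need only be bounded. The first condition is strictly weaker than the quasianalyticity condition $\sum 1/m_p=\infty$. Thus Tataru's theorem remains true in classes whose elements can be switched on and off in finite time. The second condition holds for the Gevrey class of order $s$ exactly when $s\leq2$, and it also allows classes strictly larger than that of order $2$.

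Our main tool is the parametrix method in the form given to it by Pilipovi\'c, Prangoski and Vindas \cite[Section 2.1]{PPV} for the convolution of quasianalytic ultradistributions. They build an ultrapolynomial $P$ from a tail of the sequence $m_p$, so that $P$ is large on the real axis and has no zeros in a prescribed strip. The solution $G$ of $P(D)G=\delta$ is then both regularizing and well localized. We keep one block of $N$ factors of such a product, let the strip widen with $N$, and use convolution with $G$ in place of the Gaussian multiplier in Tataru's estimate. Conjugation by this convolution is bounded on coefficients of class $\{M_p\}$, and it is given by a finite formula. The idea of a Carleman estimate with a multiplier in $D_t$ is Tataru's, and that of iterating estimates for the low frequencies of a solution comes from \cite{BKL,LL}. Our counterexamples glue Bessel modes, as in \cite{Kum,Tak}. The new point is that both arguments are run in layers whose thickness is dictated by $M_p$ through the Airy scaling at glancing rays, and that the two thicknesses agree.

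Section \ref{preli} contains the hypotheses on the sequences and on the operators. The parametrix is studied in Section \ref{sec:par}, and the Carleman estimate is proved in Section \ref{sec:carl}. In Section \ref{sec:prop} we iterate this estimate through a sequence of layers and obtain uniqueness. The counterexamples are built in Section \ref{sec:non}. Section \ref{sec:main} combines these results and derives a global uniqueness theorem.

\section{Preliminaries}\label{preli}

Let $\{M_p\}_{p\in\NN}$ be a positive sequence with $M_0=M_1=1$, and put $m_p=M_p/M_{p-1}$ for $p\geq1$. Our only standing assumption is:

\smallskip
\indent $(M.1)^*$ the sequence $\mu_p=m_p/p$ is non-decreasing.
\smallskip

\noindent Thus $\mu_p\geq1$ and $M_p=p!\,\mu_1\cdots\mu_p$. As in \cite{Kom}, $m(\rho)$ is the number of $p$ with $m_p\leq\rho$, and the associated function is
\[
M(\rho)=\sup_{p\in\NN}\log\frac{\rho^p}{M_p}=\int_0^\rho\frac{m(r)}r\,dr .
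\]
We treat wave and Schr\"odinger operators together by means of a parameter $\kappa$, equal to $1$ for the former and to $2$ for the latter. The relevant condition is:

\smallskip
\indent $(Q_\kappa)$ $\displaystyle\sum_{p=1}^\infty p^{-1/3}m_p^{-2/(3\kappa)}=\infty$.

\begin{lemma}\label{seq}
$i)$ If $(Q_\kappa)$ holds, then $M_p$ is majorized by a sequence that satisfies $(M.1)^*$ and $(Q_\kappa)$ and for which, in addition, $m_p\geq p^\kappa$ and $\sum1/m_p<\infty$.

$ii)$ If $(Q_\kappa)$ fails, then $\sum_{k\geq1}\big(2^{-k}M(2^{\kappa k})\big)^{2/3}<\infty$.
\end{lemma}

\begin{proof}
$i)$ By Cauchy's condensation test, $(Q_\kappa)$ means that the numbers $a_k=(2^km_{2^k}^{-1/\kappa})^{2/3}$ have a divergent sum. If $\kappa=2$, replace $m_p$ by $\max\{m_p,p^2\}$. Then $a_k$ becomes $\min\{a_k,1\}$, and the sum still diverges. If $\kappa=1$, replace $\mu_p$ by $\max\{\mu_p,(1+\log_2p)^{4/3}\}$. Then $a_k$ becomes the non-increasing sequence $a'_k=\min\{a_k,(1+k)^{-8/9}\}$. Either $a_k'=a_k$ for all large $k$, or $a'_1+\dots+a'_k\geq k(1+k)^{-8/9}$ for infinitely many $k$. In both cases $\sum a_k'=\infty$.

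$ii)$ We have $M(2^{\kappa k})\leq\kappa\sum_{i=1}^km(2^{\kappa i})$ and $n^{2/3}\leq\sum_{p=1}^np^{-1/3}$. Since $x\mapsto x^{2/3}$ is subadditive, the series is at most
\[
C\sum_{i\geq1}2^{-2i/3}m(2^{\kappa i})^{2/3}\leq C\sum_{p\geq1}p^{-1/3}\sum_{i:\,2^{\kappa i}\geq m_p}2^{-2i/3}\leq C'\sum_{p\geq1}p^{-1/3}m_p^{-2/(3\kappa)}.\qedhere
\]
\end{proof}

We write $z=(z_0,\dots,z_d)=(t,x)\in\RR^{1+d}$ and $D_j=-i\partial_j$. The norm of $L^2(\RR^{1+d})$ is $\|\cdot\|$. Put $J=\{0,\dots,d\}$ if $\kappa=1$, and $J=\{1,\dots,d\}$ if $\kappa=2$. The space $H^1_J$ consists of those $u\in L^2$ with $D_ju\in L^2$ for all $j\in J$.

\begin{definition}\label{defop}
A function $a$ on an open subset of $\RR^{1+d}$ is \emph{of class $\{M_p\}$ in $t$} if for each compact subset $S$ there are $C,B>0$ with $\|\partial_t^pa\|_{L^\infty(S)}\leq CB^pM_p$ for all $p\in\NN$. An \emph{operator of type $\kappa$ and class $\{M_p\}$} is an operator
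\begin{equation}\label{L}
L=(\kappa-1)D_t+\sum_{j,k\in J}D_jg^{jk}D_k+\sum_{j\in J}b^jD_j+V
\end{equation}
with the following properties. The functions $g^{jk}$, $\nabla_xg^{jk}$, $b^j$ and $V$ are of class $\{M_p\}$ in $t$. The matrix $(g^{jk})_{j,k\in J}$ is real and symmetric, and its block $(g^{jk})_{1\leq j,k\leq d}$ is positive definite. A covector $\nu$ is \emph{non-characteristic} at $z$ if $\sum_{j,k\in J}g^{jk}(z)\nu_j\nu_k\neq0$.
\end{definition}

The coefficients $b^j$ and $V$ may be complex. Type $1$ includes the wave operator of any Lorentzian metric of this regularity for which $\partial_t$ is timelike. The model operators are
\[
L_1=\partial_t^2-\Delta_x\qquad\mbox{and}\qquad L_2=-i\partial_t-\Delta_x .
\]

\begin{definition}
The operator $L$ has the \emph{unique continuation property} if the following holds at every point $z^*$ of its domain. Let $\Psi$ be a real $C^1$ function whose differential is non-characteristic at $z^*$. Let $u$ be locally in $H^1_J$, with $Lu=0$ near $z^*$ and $u=0$ on $\{\Psi>\Psi(z^*)\}$ near $z^*$. Then $u=0$ in a neighborhood of $z^*$.
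\end{definition}

\section{The parametrix}\label{sec:par}

\subsection{Construction} For an integer $N\geq2$ and $\Lambda>0$, put
\[
P(\zeta)=\left(1+\frac{i\zeta}\Lambda\right)^N,\qquad G(t)=\frac{\Lambda^Nt^{N-1}e^{-\Lambda t}}{(N-1)!}\,\mathbf 1_{(0,\infty)}(t).
\]
Then $P$ has no zeros in the strip $|\mathrm{Im}\,\zeta|<\Lambda$, and $P(D_t)G=\delta$. If $E=(1+\partial_t/\Lambda)^{-1}$, then $E^N$ is convolution with $G$ in the variable $t$. We denote by $\Pi_\Lambda$ the Fourier multiplier $\mathbf 1_{[-\Lambda,\Lambda]}(D_t)$.

\begin{lemma}\label{par}
Let $f\in L^2(\RR^{1+d})$.
\begin{itemize}
\item[$i)$] We have $\|Ef\|\leq\|f\|$ and, for every $\varepsilon>0$,
\[
\|(1-\Pi_\Lambda)E^Nf\|\leq2^{-N/2}\|f\|,\qquad\|\Pi_{\varepsilon\Lambda}f\|\leq(1+\varepsilon^2)^{N/2}\|E^Nf\|.
\]
\item[$ii)$] If $1\leq n\leq N$ and $r>0$, the $L^2$ norm of $E^nf$ on $\{z:\dist(z,\supp f)\geq r\}$ is at most $2^Ne^{-\Lambda r/2}\|f\|$.
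\item[$iii)$] If $\partial_t^pa\in L^\infty(\RR^{1+d})$ for $p\leq N$, then $E^N(af)=\widetilde a\,E^Nf$, where
\begin{equation}\label{conj}
\widetilde a\,v=\sum_{p=0}^N\binom Np(-\Lambda)^{-p}E^p\big((\partial_t^pa)v\big).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Part $i)$ follows from Plancherel's theorem. For $ii)$, apply Young's inequality and
\[
\int_r^\infty G(t)\,dt\leq e^{-\Lambda r/2}\int_0^\infty e^{\Lambda t/2}G(t)\,dt=\frac{e^{-\Lambda r/2}}{P(i\Lambda/2)}=2^Ne^{-\Lambda r/2},
\]
with $n$ in place of $N$. For $iii)$, let $T=1+\partial_t/\Lambda$. As operators, $aT=Ta-\Lambda^{-1}(\partial_ta)$. By induction, $aT^N=\sum_p\binom Np(-\Lambda)^{-p}T^{N-p}(\partial_t^pa)$. Apply this identity to $E^Nf$ and multiply by $E^N$ on the left.
\end{proof}

\subsection{Action on ultradifferentiable coefficients} By \eqref{conj}, the norm of $\widetilde a$ on $L^2$ is at most
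\[
|a|_*=\sum_{p=0}^N\binom Np\Lambda^{-p}\|\partial_t^pa\|_{L^\infty}.
\]
Moreover, if $\lambda$ stands for $D_t/\Lambda$, then $\widetilde a$ is the right quantization of the symbol
\[
a^\#(z,\lambda)=\sum_{p=0}^N\binom Np(-\Lambda)^{-p}(1+i\lambda)^{-p}\,\partial_t^pa(z).
\]
The next estimate is what ties $\Lambda$ to the sequence $M_p$.

\begin{proposition}\label{mult}
Let $a$ be compactly supported and of class $\{M_p\}$ in $t$. There is $K_0\geq1$ such that, for all $k,n\in\NN$, there is $C>0$ with
\[
|\partial_t^ka|_*\leq C\qquad\mbox{and}\qquad\|\partial_t^k\partial_\lambda^n(a^\#-a)\|_{L^\infty}\leq C\frac N\Lambda
\]
whenever $N\geq k$ and $\Lambda\geq K_0m_{2N}$.
\end{proposition}

\begin{proof}
Let $\|\partial_t^pa\|_{L^\infty}\leq CB^pM_p$ with $B\geq1$, and take $K_0=2B$. For $1\leq p\leq N$,
\[
M_{p+k}\leq2^{p+k}\,p!\,k!\,\mu_1\cdots\mu_{k+1}\,\mu_{2N}^{p-1}.
\]
Since $\binom Np\leq N^p/p!$ and $N\mu_{2N}/\Lambda\leq1/(2K_0)$, we obtain
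\[
\binom Np\Lambda^{-p}\|\partial_t^{p+k}a\|_{L^\infty}\leq C_k\frac N\Lambda\left(\frac{2BN\mu_{2N}}\Lambda\right)^{p-1}\leq C_k\frac N\Lambda\,2^{1-p}.
\]
Also $|\partial_\lambda^n(1+i\lambda)^{-p}|\leq(p+n)^n$ and $N/\Lambda\leq1$. Summation over $p$ gives both bounds.
\end{proof}

\section{A Carleman estimate}\label{sec:carl}

In this section and the next, $M_p$ has all the properties listed in Lemma \ref{seq} $i)$. By the Denjoy--Carleman theorem, there are then cut-off functions of class $\{M_p\}$ on $\RR$. We fix the following data:
\begin{itemize}
\item an open ball $\OO\subset\RR^{1+d}$ and a compact set $S\subset\OO$;
\item an operator \eqref{L} whose coefficients are compactly supported in $\RR^{1+d}$ and have the regularity of Definition \ref{defop}, the positivity condition being required only on $\overline\OO$;
\item a real polynomial $\psi$ of degree two such that $d\psi$ is non-characteristic on $\overline\OO$;
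\item a test function $\vartheta=\vartheta_1(t)\vartheta_2(x)$, equal to $1$ near $\overline\OO$, with $\vartheta_1$ of class $\{M_p\}$.
\end{itemize}
A real parameter $s$ ranges over a fixed bounded interval, and all estimates are uniform in $s$.

\subsection{The scales} We shall choose a large constant $A\geq1$ and then a large constant $K$. For $N\geq2$ put
\begin{equation}\label{scales}
\Lambda=Km_{2N},\quad h=\Lambda^{-1/\kappa},\quad l=(Nh)^{2/3},\quad\tau=\frac{AN}l,\quad\theta=h\tau=A\sqrt l .
\end{equation}
The number $l$ will be the thickness of a layer. As $m_p\geq p^\kappa$, we have
\begin{equation}\label{small}
l\leq K^{-1/3},\qquad h\leq\frac1N,\qquad\frac N\Lambda\leq l^{3/2}.
\end{equation}
We always take $K$ so large that $l\leq1/2$ and $\theta\leq1$. We call $N$ \emph{admissible} if $l\geq(\log N)^{-2}$. Along admissible $N\to\infty$ we have $h^{-1}\leq N^2$ eventually, and
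\begin{equation}\label{negl}
h^\varepsilon l^{-C}\to0\qquad\mbox{for all }\varepsilon,C>0 .
\end{equation}
Exponents $C$ in $l^{-C}$ and $N^C$ may change from line to line. They may depend on $A$ and $K$, but not on $N$.

The weight is
\[
\phi=\Phi(\psi-s),\qquad\Phi(y)=y+\frac{y^2}{2l}.
\]
Put $\phi_j=\vartheta\,\partial_j\phi$. This is a linear combination of $\vartheta\partial_j\psi$ and $\vartheta\psi\partial_j\psi$ with coefficients $O(1/l)$. Hence Proposition \ref{mult} and \eqref{small} give
\begin{equation}\label{phisharp}
|\phi_j|_*=O(1/l),\qquad\phi_j^\#-\phi_j=O(\sqrt l)\ \mbox{ together with each derivative.}
\end{equation}
Let $g_h^{jk}$ be the mollification of $g^{jk}$ in $x$ at the scale $h^{2/3}$. Applying Proposition \ref{mult} to $g^{jk}$ and $\nabla_xg^{jk}$, we get
\begin{equation}\label{gsharp}
|g^{jk}-g^{jk}_h|_*=O(h^{2/3}),\qquad(g_h^{jk})^\#-g_h^{jk}=O(l^{3/2})\ \mbox{ together with first derivatives.}
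\end{equation}
The first derivatives of $g_h^{jk}$ are bounded, and each further derivative in $x$ costs a factor $h^{-2/3}$. The constants in \eqref{phisharp} and \eqref{gsharp} do not depend on $A$, nor on $K$ once $K$ is large.

\subsection{Symbols} Write $\zeta=(\zeta_0,\dots,\zeta_d)=(\lambda,\xi)$ and $\varrho=(1+|\xi|^4+\lambda^{4/\kappa})^{1/4}$. Let $\Op(a)$ be the Weyl quantization $a^w(z,h^\kappa D_t,hD_x)$, and let $\varrho(D)=\Op(\varrho)$. A family of symbols belongs to $\Sigma^m$ if, for all $\alpha,\beta$, there is $C$ such that
\[
|\partial_z^\alpha\partial_\zeta^\beta a|\leq l^{-C}h^{-2|\alpha|/3}\varrho^m
\]
for all large admissible $N$. It belongs to $\Sigma_1^m$ if both $a$ and $\nabla_za$ belong to $\Sigma^m$. We use the bracket
\[
\{a,b\}=\sum_{j\in J}\big(\partial_{\zeta_j}a\,\partial_{z_j}b-\partial_{z_j}a\,\partial_{\zeta_j}b\big).
\]

The dilation $z=h^{2/3}z'$ turns $\Op(a)$ into a standard semiclassical operator with small parameter $h^{1/3}$. If $\kappa=2$, its symbol is evaluated at $(h\zeta_0,\xi)$, which preserves all the bounds. Every estimate of the calculus in \cite[Chapter 4]{Zw} involves finitely many seminorms, so it holds here up to a factor $l^{-C}$. In particular, $\Op\Sigma^m\cdot\Op\Sigma^n\subset\Op\Sigma^{m+n}$. For $a\in\Sigma^0$ we have $\|\Op(a)\|\leq l^{-C}$, and the sharp G\aa rding inequality reads
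\begin{equation}\label{garding}
a\geq0\quad\Longrightarrow\quad\Op(a)\geq-h^{1/3}l^{-C}.
\end{equation}
Now let $a\in\Sigma_1^m$ and $b\in\Sigma_1^n$. In the composition formula, the term of order $k\geq1$ lies in $h^{(k+2)/3}\Sigma^{m+n}$, and the remainder of order four lies in $h^{4/3}\Sigma^{m+n}$. Therefore
\begin{equation}\label{calc}
\begin{gathered}
\Op(a)\Op(b)-\Op(ab)\in h\Op\Sigma^{m+n},\\
[\Op(a),\Op(b)]-\frac hi\Op\{a,b\}\in h^{4/3}\Op\Sigma^{m+n}.
\end{gathered}
\end{equation}
If $\kappa=2$, the part of the Poisson bracket in $(t,\lambda)$ carries a factor $h^2$ and is included in the remainder. For the same reason as in \eqref{calc}, the right quantization of $a$ differs from $\Op(a)$ by an element of $h\Op\Sigma^m$.

The principal symbol of our conjugated operator will be
\[
\mathsf p=(\kappa-1)\lambda+\sum_{j,k\in J}(g_h^{jk})^\#\eta_j\eta_k,\qquad\eta_j=\zeta_j+i\theta\phi_j^\#.
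\]
It belongs to $\Sigma_1^2$, so $\mathsf q=\mathsf p/\varrho^2$ belongs to $\Sigma_1^0$.

\begin{lemma}\label{symbol}
There is $A\geq1$ with the following property. For every sufficiently large $K$ there is $C$ such that, for all large admissible $N$,
\[
\frac1i\{\overline{\mathsf q},\mathsf q\}+l^{-C}|\mathsf q|^2\geq l\qquad\mbox{if } z\in\OO,\ |\psi(z)-s|\leq l/2,\ |\lambda|\leq2 .
\]
\end{lemma}

\begin{proof}
In this proof the constants $c$, $R$ and those implicit in $O(\cdot)$ are independent of $A$, $K$ and $N$. In the region considered, $d\phi=H\,d\psi$ with $H=1+(\psi-s)/l\in[1/2,3/2]$, and
\begin{equation}\label{hess}
\partial_j\partial_k\phi=l^{-1}\partial_j\psi\,\partial_k\psi+O(1).
\end{equation}
By \eqref{phisharp} and \eqref{gsharp},
\[
\mathsf p=\sum_{j,k\geq1}g_h^{jk}\xi_j\xi_k+O(1+|\xi|+l^{3/2}|\xi|^2).
\]
So, for large $K$ and $N$, there is $R$ such that $|\mathsf q|\geq c$ when $|\xi|\geq R$. At such points the inequality holds with $C$ large, because the bracket lies in $\Sigma^0$.

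Let $|\xi|\leq R$. We compare $\mathsf p$ with
\[
\mathsf p_0=(\kappa-1)\lambda+\sum_{j,k\in J}g_h^{jk}\eta^0_j\eta^0_k,\qquad\eta_j^0=\zeta_j+i\theta\,\partial_j\phi .
\]
For $j\in J$ put $e^j=\partial_{\zeta_j}\mathsf p_0=2\sum_kg_h^{jk}\eta_k^0$. Then
\[
\frac1i\{\overline{\mathsf p}_0,\mathsf p_0\}=2\theta\sum_{j,k\in J}\partial_j\partial_k\phi\;\overline{e^j}e^k+2\,\mathrm{Im}\sum_{j,k,n\in J}\overline{e^j}\,(\partial_jg_h^{kn})\,\eta^0_k\eta^0_n .
\]
The last term is $O(\theta)$, since $g_h$ is real. Moreover,
\[
\mathrm{Im}\sum_{j\in J}e^j\partial_j\psi=2\theta H\sum_{j,k\in J}g_h^{jk}\partial_j\psi\,\partial_k\psi
\]
has modulus at least $c\theta$, since $d\psi$ is non-characteristic. By \eqref{hess} and $\theta^2=A^2l$,
\begin{equation}\label{br0}
\frac1i\{\overline{\mathsf p}_0,\mathsf p_0\}\geq2c^2A^2\theta-O(\theta).
\end{equation}
Next, $\eta_j-\eta_j^0=O(\theta\sqrt l)=O(Al)$ together with first derivatives. Also $\eta^0$ and $\partial_\zeta\eta^0$ are $O(1)$, while $\partial_z\eta^0=O(\theta/l)$. With \eqref{gsharp} and $Al\leq1\leq\theta/l$, this gives
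\[
\partial_\zeta\mathsf p_0=O(1),\quad\partial_z\mathsf p_0=O(\theta/l),\quad\partial_\zeta(\mathsf p-\mathsf p_0)=O(Al),\quad\partial_z(\mathsf p-\mathsf p_0)=O(A\theta).
\]
Hence $\{\overline{\mathsf p},\mathsf p\}-\{\overline{\mathsf p}_0,\mathsf p_0\}=O(A\theta)$. In view of \eqref{br0}, we can fix $A$ so that $i^{-1}\{\overline{\mathsf p},\mathsf p\}\geq\theta$. Finally, $\varrho$ is bounded in the present region, so for some $c'>0$
\[
\frac1i\{\overline{\mathsf q},\mathsf q\}\geq\frac{\theta}{\varrho^4}-l^{-C}|\mathsf q|\geq c'\sqrt l-l^{-C'}|\mathsf q|^2 .
\]
For large $K$ we have $c'\sqrt l\geq l$.
\end{proof}

\subsection{The estimate} From now on $A$ is fixed as in Lemma \ref{symbol}. We write $\|w\|_1=\|w\|+\sum_{j\in J}\|hD_jw\|$.

\begin{proposition}\label{carleman}
Let $K$ be sufficiently large. For all large admissible $N$,
\[
\|E^N(e^{\tau\phi}f)\|_1\leq\|E^N(e^{\tau\phi}Lf)\|+e^{-N/3}\|e^{\tau\phi}f\|_1
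\]
for every $f\in H^1_J$ such that $Lf\in L^2$ and $\supp f\subset S\cap\{|\psi-s|\leq l/4\}$.
\end{proposition}

\begin{proof}
Put $w=e^{\tau\phi}f$, $v=E^Nw$ and $y=\varrho(D)v$. Since
\begin{equation}\label{dt}
\Lambda^{-1}\partial_tv=E^{N-1}w-E^Nw
\end{equation}
and $\varrho\leq C(1+|\xi|+|\lambda|)$, we have $y\in L^2$. Also $\|v\|_1\leq C\|y\|$. With $Z_j=hD_j+i\theta\widetilde{\phi_j}$, Lemma \ref{par} $iii)$ gives
\[
h^2E^N(e^{\tau\phi}Lf)=\mathsf Pv+\mathsf Rv,
\]
where
\begin{align*}
\mathsf P&=(\kappa-1)h^2D_t+\sum_{j,k\in J}Z_j\widetilde{g_h^{jk}}Z_k,\\
\mathsf R&=\sum_{j,k\in J}Z_j\big(\widetilde{g^{jk}}-\widetilde{g_h^{jk}}\big)Z_k+h\sum_{j\in J}\widetilde{b^j}Z_j+h^2\widetilde V+i(\kappa-1)h\theta\widetilde{\phi_0}.
\end{align*}
By Proposition \ref{mult}, \eqref{phisharp} and \eqref{gsharp}, we have $\|\varrho(D)^{-1}\mathsf Rv\|\leq h^{2/3}l^{-C}\|y\|$. Let $\mathsf Q=\Op(\mathsf q)$. By \eqref{calc}, the operator $\varrho(D)^{-1}\mathsf P\varrho(D)^{-1}-\mathsf Q$ has norm at most $hl^{-C}$. Hence
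\begin{equation}\label{Qy}
\|\mathsf Qy\|\leq h^2\|E^N(e^{\tau\phi}Lf)\|+h^{2/3}l^{-C}\|y\|.
\end{equation}

Choose a real cut-off $\chi(z)\in\Sigma_1^0$ supported in $\OO\cap\{|\psi-s|<l/2\}$ and equal to $1$ in the $cl$-neighborhood of $S\cap\{|\psi-s|\leq l/4\}$. Here $c>0$ is independent of $K$ and $N$. Choose a real cut-off $\chi_0(\lambda)$ supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. By Lemma \ref{symbol}, for $C$ large enough,
\[
\frac1i\{\overline{\mathsf q},\mathsf q\}+l^{-C}\big(|\mathsf q|^2+(1-\chi)^2+(1-\chi_0)^2\big)\geq l
\]
on the whole phase space. We apply \eqref{garding} and \eqref{calc}, and use $\langle[\mathsf Q^*,\mathsf Q]y,y\rangle\leq\|\mathsf Qy\|^2$. The remainders are at most $h^{1/3}l^{-C}\|y\|^2$, and are absorbed by \eqref{negl}. Thus
\begin{equation}\label{yest}
\|y\|\leq l^{-C}\big(h^{-1/2}\|\mathsf Qy\|+\|(1-\chi)y\|+\|(1-\chi_0(D_t/\Lambda))y\|\big).
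\end{equation}

We estimate the last two terms. On the support of $1-\chi_0$ we have $|\lambda|\geq1$, so $\varrho\,|1+i\lambda|^{-N}\leq C2^{-N/2}(1+|\xi|)$ there. Hence
\[
\|(1-\chi_0(D_t/\Lambda))y\|\leq C2^{-N/2}\|w\|_1 .
\]
By \eqref{calc}, $\|(1-\chi)y\|\leq\|\varrho(D)((1-\chi)v)\|+hl^{-C}\|y\|$. By \eqref{dt} and Lemma \ref{par} $ii)$,
\[
\|\varrho(D)((1-\chi)v)\|\leq l^{-C}2^Ne^{-c\Lambda l/2}\|w\|_1\leq2^{-N}\|w\|_1
\]
for large $K$ and $N$, because $\Lambda l\geq N/\sqrt l$ by \eqref{small}.

Insert these bounds and \eqref{Qy} into \eqref{yest}. The terms containing $\|y\|$ on the right have coefficient at most $h^{1/6}l^{-C}$, and are absorbed. We obtain
\[
\|v\|_1\leq h^{3/2}l^{-C}\|E^N(e^{\tau\phi}Lf)\|+l^{-C}2^{-N/2}\|w\|_1 .
\]
Since $(\log2)/2>1/3$ and $N$ is admissible, the assertion follows for large $N$.
\end{proof}

\section{Propagation of smallness and uniqueness}\label{sec:prop}

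We keep the setting of Section \ref{sec:carl}. We assume in addition that the set $\{\psi\geq0\}$ is compact. We fix $u\in H_J^1$ such that
\begin{equation}\label{u}
\supp u\subset S\qquad\mbox{and}\qquad Lu=0\ \mbox{ in }\{\psi>0\}.
\end{equation}
Put $\mathbf u=(u,(D_ju)_{j\in J})$, and normalize $u$ so that $\|\mathbf u\|\leq1$. We also fix $0<s_*<s^*=\max\psi$, let $s\in[s_*,s^*]$, and take $K$ so large that $l\leq s_*/2$.

\subsection{Crossing one layer} We need to know that cut-off functions at the scale $l$ and the weights $e^{\pm\tau\phi}$ interact well with the parametrix.

\begin{lemma}\label{cut}
Let $\beta\in C^\infty(\RR)$ be supported in $[-l,\infty)$, with $|\beta^{(p)}|\leq B_0(BN/l)^p$ for $p\leq N$. Then
\[
|\beta(\psi-s)|_*\leq B_0e^{C_1N\sqrt l}.
\]
If moreover $\supp\beta\subset[-l,l]$, then
\[
|\beta(\psi-s)e^{\pm\tau\phi}|_*\leq B_0\exp\Big(C_1N\sqrt l+\tau\max_{\supp\beta}(\pm\Phi)\Big).
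\]
The constant $C_1$ depends only on $A$, $B$ and $\psi$.
\end{lemma}

\begin{proof}
We have $|\Phi'|\leq3$ on the complex disc $|y|\leq2l$. Cauchy's inequality on discs of radius $p/\tau\leq l$ gives
\[
|\partial_y^pe^{\pm\tau\Phi}|\leq(e^3\tau)^pe^{\pm\tau\Phi}\qquad\mbox{on }[-l,l],\quad p\leq N.
\]
So in both cases the function to be estimated is $F(\psi-s)$, with $|F^{(p)}|\leq B_1(CN/l)^p$ for $p\leq N$. Here $B_1=B_0$ in the first case and $B_1=B_0\exp(\tau\max_{\supp\beta}(\pm\Phi))$ in the second. As $\psi$ is quadratic,
\[
\partial_t^p\big(F(\psi-s)\big)=\sum_{2n\leq p}\frac{p!}{n!(p-2n)!}F^{(p-n)}(\psi-s)\,(\partial_t\psi)^{p-2n}\Big(\frac{\partial_t^2\psi}2\Big)^n .
\]
The numerical coefficient is at most $\binom pnN^n$, and $\partial_t\psi$ is bounded on $\{\psi\geq0\}$. So this derivative is bounded by $B_1(C_1N/l)^p$. Hence
\[
|F(\psi-s)|_*\leq B_1\Big(1+\frac{C_1N}{l\Lambda}\Big)^N\leq B_1e^{C_1N\sqrt l}
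\]
by \eqref{small}.
\end{proof}

\begin{definition}
Property $\PP(s,\Lambda,N)$ holds if there is a vector-valued function $\mathbf f\in L^2(\RR^{1+d})$ such that
\[
\mathbf f=\mathbf u\ \mbox{ on }\{\psi>s\},\qquad\|\mathbf f\|\leq1,\qquad\|\Pi_\Lambda\mathbf f\|\leq e^{-N}.
\]
\end{definition}

This property is preserved when $s$ increases, or when $\Lambda$ or $N$ decreases. Put $\gamma=1/(24A)$.

\begin{proposition}\label{step}
Let $K$ be sufficiently large, and let $\Lambda$ and $l$ be as in \eqref{scales}. For all large admissible $N$ and all $s\in[s_*,s^*]$,
\[
\PP(s,\Lambda,N)\quad\Longrightarrow\quad\PP(s-\gamma l,\Lambda/32,N/32).
\]
\end{proposition}

\begin{proof}
Put $\rho=\gamma l$, so that $\tau\rho=N/24$ and $6\rho\leq l/4$. Let $\mathbf f$ be as in the definition. By Lemma \ref{par} $i)$,
\begin{equation}\label{known}
\|E^N\mathbf f\|\leq e^{-N}+2^{-N/2}\leq2e^{-8\tau\rho}.
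\end{equation}
Choose smooth functions $\beta,\beta_1,\beta_2:\RR\to[0,1]$ such that
\begin{align*}
&\beta=1\mbox{ on }[-5\rho,\rho], &&\supp\beta\subset(-6\rho,2\rho),\\
&\beta_1=1\mbox{ on }[-\rho,\infty), &&\supp\beta_1\subset(-2\rho,\infty),\\
&\beta_2=1\mbox{ on }[\rho/2,\infty), &&\supp\beta_2\subset(0,\infty).
\end{align*}
By \cite[Theorem 1.4.2]{HorBook}, we may arrange that their derivatives of order $p\leq N+2$ are bounded by $(CN/\rho)^p$, with an absolute constant $C$. We take $K$ so large that, in all applications of Lemma \ref{cut} below, $C_1N\sqrt l\leq N/48=\tau\rho/2$.

We apply Proposition \ref{carleman} to $f=\beta(\psi-s)u$. By \eqref{u}, $Lf=[L,\beta(\psi-s)]u$. This is a sum of boundedly many terms
\[
a\,\beta^{(n)}(\psi-s)\,u_\nu,\qquad n=1,2,
\]
where $u_\nu$ is a component of $\mathbf u$ and $a$ belongs to a fixed finite set of functions. After multiplication by $\vartheta$, each such $a$ satisfies $|a|_*\leq C$ by Proposition \ref{mult}. Split $\beta^{(n)}$ into its parts supported in $[-6\rho,-5\rho]$ and in $[\rho,2\rho]$.

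On the first interval $\Phi\leq-4\rho$. Since $\|E^N\|\leq1$, this part contributes at most $N^Ce^{-4\tau\rho}$ to $\|E^N(e^{\tau\phi}Lf)\|$. On the second interval $\Phi\leq3\rho$, and we may replace $\mathbf u$ by $\mathbf f$. By Lemma \ref{cut} and \eqref{known}, this part contributes at most $N^Ce^{3\tau\rho+\tau\rho/2-8\tau\rho}$. Finally, $e^{-N/3}\|e^{\tau\phi}f\|_1\leq N^Ce^{-8\tau\rho+3\tau\rho}$. Therefore $w=e^{\tau\phi}f$ satisfies
\begin{equation}\label{west}
\|E^Nw\|_1\leq N^Ce^{-4\tau\rho}.
\end{equation}

Now put $\mathbf f'=\beta_1(\psi-s)\mathbf u$. Then $\|\mathbf f'\|\leq1$, and $\mathbf f'=\mathbf u$ on $\{\psi>s-\rho\}$. With $\beta_3=\beta_1-\beta_2$ we have
\[
\mathbf f'=\beta_2(\psi-s)\mathbf f+\beta_3(\psi-s)\mathbf u .
\]
The function $\beta_3$ is supported in $(-2\rho,\rho)$, where $\beta=1$ and $-\Phi\leq2\rho$. Near the support of $\beta_3(\psi-s)$,
\[
u=e^{-\tau\phi}w,\qquad D_ju=h^{-1}e^{-\tau\phi}(hD_j+i\theta\phi_j)w .
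\]
So Lemma \ref{cut}, \eqref{phisharp}, \eqref{known} and \eqref{west} give, for large $N$,
\[
\|E^N\mathbf f'\|\leq2e^{\tau\rho/2-8\tau\rho}+N^Ce^{2\tau\rho+\tau\rho/2-4\tau\rho}\leq e^{-\tau\rho}=e^{-N/24}.
\]
By Lemma \ref{par} $i)$, $\|\Pi_{\Lambda/32}\mathbf f'\|\leq(1+32^{-2})^{N/2}e^{-N/24}\leq e^{-N/32}$.
\end{proof}

\subsection{Uniqueness} Each layer costs a fixed factor in frequency. Condition $(Q_\kappa)$ says that the total thickness of the layers is infinite.

\begin{proposition}\label{sweep}
If \eqref{u} holds, then $u=0$ in $\{\psi>s_*\}$.
\end{proposition}

\begin{proof}
Fix $K$ as in Proposition \ref{step}. Let $N_k=32^k$, and let $\Lambda_k$ and $l_k$ be the corresponding values in \eqref{scales}. By $(M.1)^*$ we have $\Lambda_{k-1}\leq\Lambda_k/32$. By $(Q_\kappa)$ and the condensation test, $\sum l_k=\infty$. The indices for which $N_k$ is not admissible contribute at most $\sum(k\log32)^{-2}<\infty$ to this sum.

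Fix a large $k_0$. Choose $k_1>k_0$ such that the sum of $\gamma l_k$ over those $k\in(k_0,k_1]$ with $N_k$ admissible exceeds $s^*-s_*$. Property $\PP(s^*,\Lambda_{k_1},N_{k_1})$ holds with $\mathbf f=0$. We descend from $k_1$ to $k_0$. Suppose that $\PP(s,\Lambda_k,N_k)$ holds with $s\in[s_*,s^*]$. If $N_k$ is admissible, Proposition \ref{step} gives $\PP(\max\{s-\gamma l_k,s_*\},\Lambda_{k-1},N_{k-1})$. If it is not, we still have $\PP(s,\Lambda_{k-1},N_{k-1})$. We arrive at $\PP(s_*,\Lambda_{k_0},N_{k_0})$. Hence, for every test function $\varphi$ supported in $\{\psi>s_*\}$,
\[
|\langle u,\varphi\rangle|\leq e^{-N_{k_0}}\|\varphi\|+\|(1-\Pi_{\Lambda_{k_0}})\varphi\|.
\]
The right-hand side tends to $0$ as $k_0\to\infty$.
\end{proof}

We now return to an arbitrary sequence satisfying $(M.1)^*$.

\begin{theorem}\label{unique}
If $(Q_\kappa)$ holds, every operator of type $\kappa$ and class $\{M_p\}$ has the unique continuation property.
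\end{theorem}

\begin{proof}
Enlarging the class, we may assume that $M_p$ is as in Lemma \ref{seq} $i)$. We may also assume that $z^*=0$ and that $\nu=\nabla\Psi(0)$ has length one. Multiplying the coefficients by a cut-off function of the class, we make them compactly supported without changing them near $0$. For $\varepsilon,r>0$ put $\OO=\{|z|<r\}$ and
\[
\psi(z)=\nu\cdot z-\frac\varepsilon r|z|^2+\frac{\varepsilon r}8 .
\]
The set $\{\psi\geq0\}$ is compact, and $|\nabla\psi-\nu|\leq2\varepsilon$ on $\overline\OO$. We fix $\varepsilon$ small and then $r$ small, so that three conditions hold: $d\psi$ is non-characteristic on $\overline\OO$, $Lu=0$ near $\overline\OO$, and $\nu\cdot z\leq\varepsilon r/16$ on $\OO\cap\supp u$. The last one is possible because $\Psi$ is differentiable.

Then $\psi<0$ at all points of $\OO\cap\supp u$ with $|z|\geq r/2$. Multiply $u$ by a test function supported in $\OO$ and equal to $1$ near $\{|z|\leq r/2\}$. The product satisfies \eqref{u}. By Proposition \ref{sweep} with $s_*=\psi(0)/2$, it vanishes near $0$.
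\end{proof}

\section{Non-uniqueness}\label{sec:non}

When $(Q_\kappa)$ fails, the layers have finite total thickness. We then place one Bessel mode in each of them. The following lemma describes such a mode below its turning point. Here $J_n$ is the Bessel function of order $n\geq1$.

\begin{lemma}\label{bessel}
Let $f(y)=J_n(ne^{y-y_0})$ and $Q(y)=n^2(1-e^{2(y-y_0)})$. On $(-\infty,y_0]$ the function $f$ is positive, and $a=f'/f$ satisfies
\[
\sqrt{Q(y)}\leq a(y)\leq\min\Big\{n,\ \sqrt{Q(y-\delta)}+\frac1\delta\Big\}\qquad\mbox{for every }\delta>0 .
\]
\end{lemma}

\begin{proof}
Bessel's equation reads $f''=Qf$. Near $-\infty$ both $f$ and $f'$ are positive, and this persists as long as $Q\geq0$. The function $f'^2-Qf^2$ tends to $0$ at $-\infty$ and has derivative $-Q'f^2\geq0$. Hence $a\geq\sqrt Q$. Thus $a'=Q-a^2\leq0$ and $a\leq a(-\infty)=n$.

Fix $y$ and put $b=a-\sqrt{Q(y-\delta)}$. If $b(y)>0$, then $b>0$ on $[y-\delta,y]$. There $b'\leq Q(y-\delta)-a^2\leq-b^2$. So $(1/b)'\geq1$, and $b(y)\leq1/\delta$.
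\end{proof}

\begin{theorem}\label{nonunique}
Let $d=2$ and suppose that $(Q_\kappa)$ fails. There are complex-valued $u,V\in C^\infty(\RR^3)$ such that
\[
(L_\kappa+V)u=0,\qquad\supp u=\{(t,x):|x|\geq1\},
\]
and $|\partial_t^p\partial_x^\alpha V|\leq C_\alpha(2e)^pM_p$ on $\RR^3$ for all $p$ and $\alpha$.
\end{theorem}

\begin{proof}
We use coordinates $x=e^y(\cos\omega,\sin\omega)$. Let $\varepsilon=10^{-3}$ and put
\[
n_k=2^k,\qquad\Lambda_k=2^{\kappa(k+1)},\qquad N_k=k^2+\lceil4M(\Lambda_k)\rceil,\qquad l_k=\Big(\frac{2N_k}{\varepsilon n_k}\Big)^{2/3}.
\]
Then $l_k\geq2^{-k}$ and $l_{k+1}\geq2^{-2/3}l_k$. By Lemma \ref{seq} $ii)$, the numbers $y_k=\sum_{j\geq k}l_j$ are finite and decrease to $0$. Fix $k_0\geq2$ with $y_{k_0}\leq1/2$, and consider only $k\geq k_0$. With $\xi_k=n_ke^{-y_k}$ and constants $c_k>0$, let
\[
U_k=c_k\,e^{i(n_k\omega-\xi_k^\kappa t)}J_{n_k}(\xi_k|x|).
\]
Each $U_k$ solves $L_\kappa U_k=0$, and $|U_k|$ depends only on $y$. Lemma \ref{bessel} applies to $a_k=\partial_y\log|U_k|$ on $(-\infty,y_k]$.

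The intervals $I_k=[y_{k+1}-4\varepsilon l_k,\,y_{k+1}]\subset(y_{k+2},y_{k+1}]$ are disjoint. On $I_k$, Lemma \ref{bessel} with $\delta=\varepsilon l_k$ gives
\[
a_k\geq n_k\sqrt{1-e^{-2l_k}}\geq n_k\sqrt{l_k},\qquad a_{k+1}\leq2n_k\sqrt{10\varepsilon l_k}+\frac{n_k\sqrt{l_k}}{2N_k}\leq\frac12n_k\sqrt{l_k}.
\]
Choose the $c_k$ recursively so that $|U_k|$ and $|U_{k+1}|$ take a common value $B_k$ at the midpoint of $I_k$. Let $I_k^-$ be the left quarter of $I_k$ and $I_k^+$ its right quarter. Since $\varepsilon n_kl_k^{3/2}=2N_k$,
\begin{equation}\label{ratio}
|U_k|\leq e^{-N_k}|U_{k+1}|\ \mbox{ on }I_k^-,\qquad|U_{k+1}|\leq e^{-N_k}|U_k|\ \mbox{ on }I_k^+.
\end{equation}

Let $\chi_k(y)$ be a smooth function with values in $[0,1]$ that rises from $0$ to $1$ inside $I_k^-$, stays equal to $1$ up to $I_{k-1}^+$, and falls to $0$ inside $I_{k-1}^+$. For $k=k_0$ we let it stay equal to $1$ to the right of $I_k^-$. We can arrange that $|\chi_k^{(j)}|\leq C_j2^{jk}$. Define
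\[
u=\sum_{k\geq k_0}\chi_k(y)U_k\quad\mbox{for }|x|>1,\qquad u=0\quad\mbox{for }|x|\leq1 .
\]

We first check that $u$ is smooth. The function $|U_k|$ increases on $(-\infty,y_k]$. So, for $k>k_0$, its value at $y_{k+1}$ is at most $B_{k-1}$. The lower bound for $a_k$ on $I_k$ then gives $B_k\leq e^{-4N_k}B_{k-1}$. On the support of $\chi_{k+1}$ we get, using \eqref{ratio} at $y_{k+1}$,
\[
|U_{k+1}|\leq B_{k-1}\leq Ce^{-(k-1)^2}.
\]
We have $0\leq a_k\leq n_k$ and $a_k'=n_k^2(1-e^{2(y-y_k)})-a_k^2$. Hence every fixed derivative of $\chi_kU_k$, $k>k_0$, is $O(2^{Ck}|U_k|)$, and so tends to $0$ uniformly as $k\to\infty$. At most two terms of the series are non-zero at any point, so $u\in C^\infty(\RR^3)$. Two consecutive modes have different angular frequencies and cannot cancel on an open set. Hence $\supp u=\{|x|\geq1\}$.

Outside the intervals $I_k^\pm$ we have $L_\kappa u=0$, and there we set $V=0$. On $I_k^\pm$, let $U$ be the smaller of the two modes in \eqref{ratio}. Let $\chi$ be its cut-off function, let $a=\partial_y\log|U|$, and let $W$ be the quotient of $U$ by the larger mode. The cut-off function of the larger mode equals $1$ there, and $L_\kappa u=-e^{-2y}(\chi''+2a\chi')U$. So the equation holds with
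\[
V=e^{-2y}(\chi''+2a\chi')\frac W{1+\chi W}.
\]
The dependence of $W$ on $t$ is through a factor $e^{i\lambda t}$ with $|\lambda|\leq\Lambda_k$. By \eqref{ratio}, $|W|\leq e^{-N_k/2}\leq1/2$ in the strip $|\mathrm{Im}\,t|\leq N_k/(2\Lambda_k)$. As before, derivatives in $x$ cost only powers of $2^k$. Cauchy's inequality yields
\begin{equation}\label{Vest}
|\partial_t^p\partial_x^\alpha V|\leq C_\alpha2^{C_\alpha k}e^{-N_k/2}\,p!\Big(\frac{2\Lambda_k}{N_k}\Big)^p\qquad\mbox{on }I_k^\pm .
\end{equation}

We claim that
\begin{equation}\label{last}
p!\Big(\frac{\Lambda_k}{N_k}\Big)^p\leq e^pe^{M(\Lambda_k)}M_p,\qquad p\in\NN .
\end{equation}
For $p\leq N_k$ the left-hand side is at most $\Lambda_k^p\leq e^{M(\Lambda_k)}M_p$. Next, $m(\Lambda_k/e)\leq M(\Lambda_k)<N_k$, so $m_{N_k}>\Lambda_k/e$. By $(M.1)^*$, $m_p\geq p\Lambda_k/(eN_k)$ for $p\geq N_k$, and \eqref{last} follows by induction on $p$.

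As $N_k\geq k^2+4M(\Lambda_k)$, \eqref{Vest} and \eqref{last} give
\[
|\partial_t^p\partial_x^\alpha V|\leq C_\alpha2^{C_\alpha k}e^{-k^2/2}(2e)^pM_p\qquad\mbox{on }I_k^\pm .
\]
Thus $V$ is smooth across $|x|=1$ and satisfies the stated bounds.
\end{proof}

\section{Characterization of unique continuation}\label{sec:main}

We can now state the main result.

\begin{theorem}\label{main}
Let $d\geq2$, let $\kappa\in\{1,2\}$, and let $M_p$ satisfy $(M.1)^*$. The following are equivalent:
\begin{itemize}
\item[$i)$] every operator of type $\kappa$ and class $\{M_p\}$ has the unique continuation property;
\item[$ii)$] if $V\in C^\infty(\RR^{1+d})$ and all $\partial_x^\alpha V$ are of class $\{M_p\}$ in $t$, then every smooth solution of $(L_\kappa+V)u=0$ that vanishes in the cylinder $\{x_1^2+x_2^2<1\}$ vanishes in a neighborhood of its closure;
\item[$iii)$] $\displaystyle\sum_{p=1}^\infty p^{-1/3}m_p^{-2/(3\kappa)}=\infty$.
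\end{itemize}
\end{theorem}

\begin{proof}
The implication $iii)\Rightarrow i)$ is Theorem \ref{unique}. The boundary of the cylinder is non-characteristic, so $i)\Rightarrow ii)$. If $iii)$ fails, the functions of Theorem \ref{nonunique}, taken constant in $x_3,\dots,x_d$, contradict $ii)$.
\end{proof}

\begin{example}
Let $\kappa=1$. Since $p^{-1/3}m_p^{-2/3}\geq1/m_p$, unique continuation holds in every quasianalytic class satisfying $(M.1)^*$. For $m_p=p(\log ep)^\alpha$, $\alpha\geq0$, it holds if and only if $\alpha\leq3/2$. When $1<\alpha\leq3/2$, this class contains non-zero functions of compact support.

Let $\kappa=2$. For the Gevrey sequences $M_p=p!^s$, $s\geq1$, unique continuation holds if and only if $s\leq2$. For $m_p=p^2(\log ep)^\alpha$, $\alpha\geq0$, it holds if and only if $\alpha\leq3$.
\end{example}

\begin{remark}
The potential in Theorem \ref{nonunique} is complex-valued. We do not know whether the same threshold is sharp for real potentials.
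\end{remark}

The global statement that is used in control theory follows from the local one, as it does for analytic coefficients.

\begin{corollary}
Assume $(Q_\kappa)$. Let $X\subset\RR^d$ be open and connected, and let $Y\subset X$ be open and non-empty. Let $L$ be of type $\kappa$ and class $\{M_p\}$ on $(-T,T)\times X$. Suppose that $u$ is locally in $H^1_J$, solves $Lu=0$, and vanishes on $(-T,T)\times Y$.
\begin{itemize}
\item[$i)$] If $\kappa=2$, then $u=0$.
\item[$ii)$] Let $\kappa=1$, and let the principal part of $L$ be that of $\partial_t^2-\Delta_g$ for a Lipschitz Riemannian metric $g$ on $X$. Then $u=0$ on $\{|t|+\dist_g(x,Y)<T\}$.
\end{itemize}
\end{corollary}

\begin{proof}
Fix $0<T'<T$ and $\varepsilon>0$. The function
\[
F(x)=\min\big(\{T'\}\cup\{\sqrt{t^2+\varepsilon^2}:(t,x)\in\supp u\}\big)
\]
is lower semicontinuous and equals $T'$ on $Y$. Let $\varphi\in C^1$ touch $F$ from below at $x^*$. If $F(x^*)=T'$, then $d\varphi(x^*)=0$. Otherwise $\varphi(x)-\sqrt{t^2+\varepsilon^2}$ has a local maximum on $\supp u$ at a point $(t^*,x^*)$. By Theorem \ref{unique}, its differential there cannot be non-characteristic. So $d\varphi(x^*)=0$ in case $i)$, and $|d\varphi(x^*)|_g\leq1$ in case $ii)$.

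A lower semicontinuous function on a ball, all of whose subgradients have norm at most $c$, is $c$-Lipschitz \cite{CSW}. We apply this on small balls, where $g$ is nearly constant. It follows that $F=T'$ in case $i)$, and that $F\geq T'-\dist_g(\cdot,Y)$ in case $ii)$. Let $\varepsilon\to0$ and $T'\to T$.
\end{proof}

\end{document}
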